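\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\def\prf{\noindent{\bf Proof~: }}
\def\qed{\hspace{.1in}{\bf QED}}
\def\P{{\mathsf P}}
\def\E{{\mathsf E}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\NN{{\mathbb N}}
\def\cF{{\mathcal F}}
\def\one{{\bf 1}}
\def\eps{\epsilon}
\def\dist{\mathsf{dist}}

\begin{document}
\title{The diffusive phase of vertex-reinforced random walks and its square root threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the walk on $\ZZ^d$ that moves to a neighbor already visited $k$ times with probability proportional to $(1+\eps k)^\alpha$, where $0<\alpha<1$. For $d\ge7$ we prove that a diffusive phase exists if and only if $\alpha\le1/2$. When $\alpha\le 1/2$ and $\eps$ is small, the walk is transient and rescales to Brownian motion. When $\alpha>1/2$, however small $\eps$ is, it stays within distance $O(\log n)$ of the origin with positive probability. The same holds in dimensions $5$ and $6$ for $\alpha\neq1/2$. The proof combines a Harnack inequality for local times with an induction on the time horizon.

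\paragraph{Keywords:} Processes with reinforcement, Vertex-reinforced random walks, Transience, Invariance principle, Phase transition.
\end{abstract}

\section{Introduction}
Let $w:\NN\to[1,\infty)$ be a nondecreasing map with $w(0)=1$, called the {\em weight}. We study the nearest neighbor process $(X_n)$ on $\ZZ^d$, with natural filtration $(\cF_n)$, defined by $X_0=0$ and
\begin{equation}\label{eq:def}
\P(X_{n+1}=y\,|\,\cF_n)=\frac{w(\ell_n(y))}{\sum_{z\sim X_n}w(\ell_n(z))},\qquad y\sim X_n .
\end{equation}
Here $\ell_n(y)=\sum_{k\le n}\one_{X_k=y}$ is the {\em local time} at $y$. This is the {\em vertex-reinforced random walk} (VRRW), introduced by Pemantle (1992) for linear $w$. Volkov (2006) initiated the study of weights of order $k^\alpha$.

On a finite state space such processes are handled by averaging. Bena\"{\i}m (1997) related the occupation measure to a differential equation. Bena\"{\i}m and Raimond (2008) showed that averaging survives when the transition matrices degenerate, provided they do so slowly. On $\ZZ$, the linear walk ends up on five sites (Pemantle and Volkov (1999), Tarr\`es (2004)). With weight $k^\alpha$ it is recurrent for $\alpha<1/2$ (Chen and Kozma (2014), Singh (2014)), and in fact for all $\alpha<1$ (Qin (2026)). In higher dimensions the known results concern trapping, for linear or stronger weights (Volkov (2001), Bena\"{\i}m and Tarr\`es (2011), Cotar and Thacker (2017)).

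This paper asks when the reinforcement averages out on $\ZZ^d$, leaving a Brownian motion. To our knowledge, transience on $\ZZ^d$ had not been proved for any unbounded $w$. The closest results concern the once edge-reinforced walk with small reinforcement, which is diffusive for $d\ge6$ by Elboim and Kozma (2026) and for $d\ge4$ by Collevecchio and Tarr\`es (2026). That walk is a uniformly small perturbation of the simple random walk. An unbounded weight raises two further difficulties:
\begin{description}
\item[(a)] The probabilities (\ref{eq:def}) are not bounded below, so the walk may be unable to step away from its range.
\item[(b)] The time needed to leave a box is not bounded uniformly in the past.
\end{description}
We show that both can be overcome when $w^2$ is concave, and that for $\alpha>1/2$ the invariance principle fails in every dimension.

The general plan of the proof is due to Elboim and Sly (2022) and Elboim and Kozma (2026). From them we take the induction on time, the relaxed times, the concatenation of independent pieces, and the idea that a range of large capacity offers many chances to escape. The main new tool is a Harnack inequality valid at all times (Proposition \ref{th:harnack}). We also replace the adversarial model of Elboim and Kozma by a joint estimate on distant defects (Lemma \ref{th:joint}).

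\subsection*{Outline of contents}
The main result is stated in section \ref{sec:notation}. Section \ref{sec:est} proves the two estimates on local times that deal with (a) and (b). Section \ref{sec:appli} treats examples and shows that the square root is the exact threshold. The main result is proved in section \ref{sec:proof}.

\section{Notation, hypotheses and main results}\label{sec:notation}
We write $|\cdot|$ for the $\ell^1$ norm, $\dist$ for the associated distance, $B(x,r)$ for its closed balls in $\ZZ^d$, and $\|\cdot\|$ for the Euclidean norm. Set
$$A_n=\{X_0,\dots,X_n\},\qquad w_n(x)=w(\ell_n(x)),\qquad N_n(x)=\sum_{y\sim x}w_n(y).$$

\begin{hypothesis}\label{hyp:1}
The sequence $(w(k)^2)_{k\ge0}$ is concave, and $w(1)\le1+\eps$ with $\eps\le1$.
\end{hypothesis}
In particular
\begin{equation}\label{eq:small}
w(k)^2\le1+3\eps k .
\end{equation}

\begin{hypothesis}\label{hyp:2}
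One of the following holds:
\begin{description}
\item[(i)] $d\ge7$;
\item[(ii)] $d\ge5$, and $w(k)\le(1+k)^\alpha$ for some $\alpha<1/2$ and all $k$.
\end{description}
\end{hypothesis}

We call the walk {\em diffusive} if $(X_{\lfloor nu\rfloor}/\sqrt n)_{u\ge0}$ converges in law, for uniform convergence on compact sets, to a positive multiple of a standard Brownian motion in $\RR^d$.

\begin{theorem}\label{th:main}
There exists $\eps_0>0$, depending only on $d$ (and on $\alpha$ in case (ii)), such that under hypotheses \ref{hyp:1} and \ref{hyp:2} with $\eps\le\eps_0$ the walk is diffusive and visits every site a finite expected number of times. In particular $|X_n|\to\infty$ almost surely.
\end{theorem}

\subsection{Background: two classical inequalities}
The first is the multidimensional Berry--Esseen bound (Bentkus (2003)).

\begin{proposition}\label{th:BE}
Let $\xi_1,\dots,\xi_k$ be i.i.d.\ centered vectors in $\RR^d$ with identity covariance. On every convex set, the law of $k^{-1/2}\sum_i\xi_i$ differs from the standard Gaussian law by at most $C(d)\,\E\|\xi_1\|^3/\sqrt k$.
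\end{proposition}

The second is a form of Khasminskii's lemma.

\begin{proposition}\label{th:kh}
Let $(a_n)$ be nonnegative random variables, not necessarily adapted, whose sum is at most a constant $C$. Set $b_n=\E(a_n|\cF_n)$. Then $\E\exp(\sum_nb_n/2C)\le2$.
\end{proposition}
\prf We have $\E(\sum_{n\ge m}b_n|\cF_m)\le C$. Hence
$$\E\Big(\sum_n b_n\Big)^k\le k!\,\E\sum_{n_1\le\dots\le n_k}b_{n_1}\cdots b_{n_k}\le k!\,C^k,$$
and it suffices to expand the exponential. \qed

\section{Estimates on local times}\label{sec:est}
Extend $w$ to $\RR^+$ by interpolating $w^2$ linearly. Set $W(u)=\int_0^udv/w(v)$, $W_n(y)=W(\ell_n(y))$ and
$$H_n(x)=\sum_{k<n}\frac{\one_{X_k=x}}{N_k(x)},\qquad S_n(y)=\sum_{x\sim y}H_n(x),\qquad Y_n(y)=\sum_{k<n}\frac{\one_{X_{k+1}=y}}{w_k(y)}.$$
Weighted counts of this kind go back to Tarr\`es (2004). We have $|Y_n(y)-W_n(y)|\le1$, and $S_n(y)$ is the compensator of $Y_n(y)$, whose jumps are at most $1$. Since $|e^x-1-x|\le x^2$ on $[-1,1]$, for $0<\theta\le1/2$ the processes
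\begin{equation}\label{eq:super}
e^{\theta((1-\theta)S_n(y)-Y_n(y))}\qquad\mbox{and}\qquad e^{\theta((1-\theta)Y_n(y)-S_n(y))}
\end{equation}
are supermartingales. This is true for every weight.

\subsection{Estimates based on concavity}
With $\theta_i=2^{-i}$, define
$$K_y=1\vee\sup_{n\ge0,\,i\ge1}\Big[\theta_i\big((1-\theta_i)S_n(y)-Y_n(y)\big)-i\Big],\qquad K^*_y=\sup_z\frac{K_z}{(1+|z-y|)^4}.$$
If the sites $y_j$ are at mutual distance at least $3$ and $\lambda_j\ge1$, then
\begin{equation}\label{eq:K}
\P(K_{y_j}>\lambda_j\mbox{ for all }j)\le e^{-\sum_j\lambda_j}.
\end{equation}
Indeed, choose an index $i_j$ for each $j$, and stop the first process in (\ref{eq:super}), taken at $y_j$ with $\theta_{i_j}$, when it exceeds $e^{\lambda_j+i_j}$. At most one of these processes moves at each step, so their product is a supermartingale. Markov's inequality and a sum over the $i_j$ give (\ref{eq:K}). In particular $K^*_y<\infty$ almost surely. Note also that $K^*_z\le16K^*_y$ when $z\sim y$.

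\begin{proposition}[Harnack inequality]\label{th:harnack}
Assume hypothesis \ref{hyp:1}. There is $C=C(d)$ such that, for all $n$ and all $z\sim y$,
\begin{description}
\item[(i)] $1+W_n(z)\le CK^*_y\,(1+W_n(y))$;
\item[(ii)] $N_n(y)\le CK^*_y\,w_n(y)$, provided $\ell_n(y)\ge1$.
\end{description}
\end{proposition}
\prf We use twice the following fact about nonnegative numbers:
\begin{equation}\label{eq:elem}
a\le b+c\,a^{3/4}\quad\Longrightarrow\quad a^{1/4}\le b^{1/4}+c .
\end{equation}
Write $S=S_n(y)$ and $K=K_y$. By definition of $K$, for all $i\geq 1$,
$$S\le W_n(y)+1+\theta_iS+2K/\theta_i^2 .$$
If $S\ge K$, take $\theta_i$ between $\frac12(K/S)^{1/4}$ and $(K/S)^{1/4}$. This gives $S\le W_n(y)+10K^{1/4}S^{3/4}$, which is also true if $S<K$. Set $b_y=20(K^*_y)^{1/4}$. By (\ref{eq:elem}),
\begin{equation}\label{eq:S}
S_n(y)^{1/4}\le W_n(y)^{1/4}+b_y/2 .
\end{equation}
Let $V_n(y)=\sum_{z\sim y}W_n(z)$ and $q=56d$. We shall prove by induction on $n$ that, for all $y$,
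\begin{equation}\label{eq:V}
V_n(y)^{1/4}\le q\,(W_n(y)^{1/4}+b_y).
\end{equation}
The function $\phi=w\circ W^{-1}$ is positive, nondecreasing and concave, because $\phi'\circ W=(w^2)'/2$. Thus $N_n(y)\le2d\,\phi(V_n(y)/2d)$, and $\phi(\theta u)\le\theta\phi(u)$ for $\theta\ge1$. When $\ell_n(y)\ge1$, (\ref{eq:V}) therefore implies
\begin{equation}\label{eq:N}
N_n(y)\le q^4\big(1+b_yW_n(y)^{-1/4}\big)^4w_n(y).
\end{equation}

Assume (\ref{eq:V}) at all times before $n$. Apply (\ref{eq:N}) at the successive visits to a site $z$, and use $(1+x)^{-4}\ge1-4x$:
$$q^4H_n(z)\ge\sum_{k=1}^{\ell_n(z)-1}\frac{1-4b_zW(k)^{-1/4}}{w(k)}\ge W_n(z)-7b_zW_n(z)^{3/4}.$$
For the last inequality, comparison with integrals shows that $\sum_k1/w(k)$ is at least $W_n(z)-(1\wedge W_n(z))$, and that $\sum_kW(k)^{-1/4}/w(k)$ is at most $\frac43W_n(z)^{3/4}$. Summing over $z\sim y$, where $b_z\le2b_y$, we get
$$V_n(y)\le q^4S_n(y)+28d\,b_yV_n(y)^{3/4}.$$
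By (\ref{eq:elem}) and (\ref{eq:S}), $V_n(y)^{1/4}\le q(W_n(y)^{1/4}+b_y/2)+28d\,b_y$. This is (\ref{eq:V}) at time $n$.

Assertion (i) follows from (\ref{eq:V}), and (ii) from (\ref{eq:N}) and $W(1)\ge1/2$. \qed

\medskip
By (\ref{eq:small}), $k\le4W(k)^2$ for every integer $k$. Hence (i) bounds the local time at a site in terms of its distance to an unvisited site.

\subsection{Estimates based on energy}
Let $\Theta_n=\sum_{k<n}1/(w_k(X_k)N_k(X_k))$. Measured with this clock, exit times are polynomial whatever the past and whatever the weight.

\begin{proposition}\label{th:energy}
Let $\sigma$ be a finite stopping time and $R\ge1$. Let $\tau$ be the first time $n\ge\sigma$ such that $X_n\notin B(x_0,R)$. Then $\E(\Theta_\tau-\Theta_\sigma|\cF_\sigma)\le C(d)R^{2d+1}$.
\end{proposition}
\prf Condition on $\cF_\sigma$, count time and $\Theta$ from $\sigma$, and stop at $\tau$. The walk uses the conductances $c_k(x,y)=w_k(x)w_k(y)$, which are at least $1$ and nondecreasing in $k$. Let $J_k(x,y)$ be the number of steps from $x$ to $y$ minus the number from $y$ to $x$, up to time $k$. For an edge $e$ set
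$$I_n(e)=\sum_{k<n}\frac{J_{k+1}(e)-J_k(e)}{c_k(e)},\qquad {\cal E}_n(e)=\sum_{k<n}\frac{J_{k+1}(e)^2-J_k(e)^2}{c_k(e)}.$$
Summation by parts writes $I_n(e)$ as a combination of the $J_k(e)$ with nonnegative coefficients of sum $1/c_0(e)\le1$. The same combination of the $J_k(e)^2$ is ${\cal E}_n(e)$. Hence $I_n(e)^2\le{\cal E}_n(e)$.

When $X_k=x$ we have $\sum_yJ_k(x,y)\le0$. The conditional mean increment of $\sum_e{\cal E}_k(e)$ is then
$$\frac{\sum_{y\sim x}(2J_k(x,y)+1)}{w_k(x)N_k(x)}\le2d\,(\Theta_{k+1}-\Theta_k).$$
Thus $\E\sum_eI_n(e)^2\le2d\,\E\Theta_n$.

Let $T_n(x)$ be the part of $\Theta_n$ accumulated at $x$. The processes $I_n(x,y)-T_n(x)+T_n(y)$ are martingales. As $c_k\ge1$, their variances add up to at most $2d\,\E\Theta_n$. Therefore
$$\E\sum_{\{x,y\}}(T_n(x)-T_n(y))^2\le8d\,\E\Theta_n .$$
Since $T_n$ vanishes outside the ball, this sum over edges is at least $(\max T_n)^2/3R\ge\Theta_n^2/(3R)^{2d+1}$. So $\E\Theta_n\le8d(3R)^{2d+1}$ for all $n$. \qed

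\section{Some applications}\label{sec:appli}
\subsection{Power weights}
\begin{corollary}[phase transition]\label{th:power}
Let $w(k)=(1+\eps k)^\alpha$ with $0<\alpha<1$. Suppose that $d\ge7$, or that $d\ge5$ and $\alpha\ne1/2$.
\begin{description}
\item[(i)] If $\alpha\le1/2$, the walk is transient and diffusive for all small $\eps>0$.
\item[(ii)] If $\alpha>1/2$, it is diffusive for no $\eps>0$.
\end{description}
\end{corollary}
\prf Assertion (i) is a case of Theorem \ref{th:main}. Assertion (ii) follows from Theorem \ref{th:trap} below, which forces any limit law of $X_n/\sqrt n$ to have an atom at $0$. \qed

\subsection{Slower weights}
For $d\ge5$ and small $\eps$, Theorem \ref{th:main} also applies to $w(k)=(1+\eps\log(1+k))^{1/2}$. It applies as well to the once site-reinforced walk of Sapozhnikov (1994), for which $w(k)=1+\eps\one_{k\ge1}$.

\subsection{A remark on hypothesis \ref{hyp:1}}
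Above the square root, the argument of Proposition \ref{th:harnack} runs in the opposite direction and confines the walk.

\begin{theorem}\label{th:trap}
Let $d\ge1$ and $w(k)=(1+\eps k)^\alpha$, with $\eps>0$ and $1/2<\alpha<1$. There is $C$ such that, with positive probability, $|X_n|\le C\log n$ for all $n\ge2$.
\end{theorem}
\prf We have $\sum_{k=1}^\ell1/W(k)\sim\frac{1-\alpha}\alpha w(\ell)$, and $\frac{1-\alpha}\alpha<1$. Fix $\Gamma>1$, $\delta\in(0,1/4)$ and $C$ such that, for all $\ell$,
\begin{equation}\label{eq:gain}
\frac{\Gamma}{(1-2\delta)^2}\sum_{k=1}^\ell\frac1{W(k)}\le(1-\delta)w(\ell)+C .
\end{equation}
Let $m_y=(L+|y|)^{2d}$. Condition the walk to oscillate between $0$ and a neighbor $e$ up to a large time $n_0$. Consider the event that, for all $n\ge n_0$ and $y\in A_n$,
\begin{equation}\label{eq:good}
S_n(y)\ge1/m_y\qquad\mbox{and}\qquad S_n(y)\ge(1-\delta)W_n(y)-m_y .
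\end{equation}
The first inequality holds at $0$ and $e$ when $n_0$ is large. At another site it fails with probability at most $1/m_y$, since the increments of $S_n(y)$ are the conditional probabilities of a first visit. For large $n_0$ we have $(1-\delta)Y_{n_0}\le S_{n_0}$ at all sites. By (\ref{eq:super}), the second inequality then fails with probability at most $e^{-\delta(m_y-1)}$. We can thus fix $L$ so that (\ref{eq:good}) has conditional probability at least $1/2$ for all large $n_0$.

Let $P_y=C'm_y^{1+1/(1-\alpha)}$, with $C'$ large. Choose $\lambda$ so large that $\lambda_y=\lambda\Gamma^{|y|}$ satisfies $\Gamma\sum_{z\sim y}P_z\le\delta\lambda_y/m_y$ for all $y$. Then choose $n_0$ so large that $\lambda_yH_{n_0}(y)\le\delta w_{n_0}(y)$ for all $y$. This is possible because $H_{n_0}$ vanishes outside $\{0,e\}$ and is $O(n_0^{1-\alpha})$. We claim that under (\ref{eq:good}), for all $y$ and $n\ge n_0$,
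\begin{equation}\label{eq:H}
\lambda_yH_n(y)\le w_n(y)+P_y .
\end{equation}
Assume this up to time $n$. Let $n_0\le k\le n$ and $y=X_k$. Summing (\ref{eq:H}) over the neighbors of $y$ gives $\lambda_yS_k(y)\le\Gamma N_k(y)+\delta\lambda_y/m_y$. Hence
\begin{equation}\label{eq:steep}
\Gamma N_k(y)\ge(1-\delta)\lambda_yS_k(y).
\end{equation}
We have $S_k(y)\ge(1-2\delta)W_k(y)$ as soon as $W_k(y)\ge m_y/\delta$. This leaves $O(m_y^{1/(1-\alpha)})$ visits to $y$, for which we use $S_k(y)\ge1/m_y$. Summing $1/N_k(y)$ over the visits and using (\ref{eq:gain}), we obtain for every $y$
$$\lambda_y(H_{n+1}(y)-H_{n_0}(y))\le(1-\delta)w_n(y)+P_y,$$
with $C'$ independent of $\lambda$ and $n_0$. This proves (\ref{eq:H}) at time $n+1$.

Finally (\ref{eq:steep}) gives $\lambda_{X_n}/m_{X_n}=O(n^\alpha)$, that is $|X_n|=O(\log n)$. \qed

\begin{remark}{\rm
We do not prove that this confinement is almost sure. The existence of a diffusive phase is also left open for $d=3,4$, and for $\alpha=1/2$ when $d=5,6$.}
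\end{remark}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}
A {\em fresh walk} is a process with the law of $X$. Let $\zeta=1/(100d)$, let $0<\eta\le\zeta/2$, and set $\pi(n)=\exp(-(\log n)^{1.1})$. For an integer $t\ge1$, consider the following approximate Markov property.
\begin{description}
\item[$(P_t)$] For every stopping time $\sigma\le t$ one can construct a fresh walk $Z$, independent of $\cF_\sigma$, such that for $1\le n\le t$
$$\P\big(\sigma\le n,\ |X_n-X_\sigma-Z_{n-\sigma}|>n^\eta\big)\le\pi(n).$$
\end{description}
We call $Z$ the {\em restart} of $X$ at $\sigma$. Property $(P_1)$ is trivial.

\begin{proposition}\label{th:step}
There exist $\eta$ and $\eps_0$ such that, for $\eps\le\eps_0$ and all $t$, $(P_t)$ implies $(P_{2t})$.
\end{proposition}

From now on we assume $(P_t)$. Constants may depend on $d$, $\alpha$, $\eta$ and on auxiliary exponents, but never on $t$ or $w$. A quantity is {\em negligible in $L$} if it is $O(L^{-p})$ for every $p$. The number $\eps_0$ is chosen last. By (\ref{eq:small}), we may therefore assume that $X$ is as close as we wish to the simple random walk during any fixed number of steps.

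The error in $(P_t)$ is at most $2n$. Hence, outside an event of probability negligible in $L$,
\begin{equation}\label{eq:restart}
|X_n-X_\sigma-Z_{n-\sigma}|\le(L\vee n)^\eta\qquad\mbox{for all }\sigma\le n\le t .
\end{equation}

\subsection{The fresh walk up to time $t$}
\begin{lemma}\label{th:clt}
Let $n\le t$.
\begin{description}
\item[(i)] For $\delta>0$, $\P(\max_{k\le n}|X_k|>n^{1/2+\delta})$ is negligible in $n$.
\item[(ii)] If $n$ is a power of two, then $n/4\le\E\|X_n\|^2\le4n$.
\item[(iii)] Let $n\to\infty$, with $t$ and $w$ allowed to vary. Every subsequence of $(X_{\lfloor nu\rfloor}/\sqrt n)_{u\le1}$ has a further subsequence converging in law to a Brownian motion with covariance $vI/d$, where $1/4\le v\le4$.
\end{description}
\end{lemma}
\prf Let $m$ be the power of two such that $m\le n^{3/4}<2m$. Restart $X$ at time $m$, restart the new walk at its time $m$, and so on. The initial pieces of length $m$ of these walks are i.i.d. By (\ref{eq:restart}), their concatenation stays within $Cn^{1/4+\eta}$ of $X$ on $[0,n]$, except with negligible probability. We call this the {\em block decomposition}. By lattice symmetry, $X_m$ is symmetric and its covariance is a multiple of $I$.

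Suppose that (i) holds with an exponent $\theta>1/2$ in place of $1/2+\delta$. Apply Hoeffding's inequality to the block increments truncated at $m^\theta$. This gives (i) with any exponent larger than $3\theta/4+1/8$. Iterating from $\theta=1$ proves (i).

Let $u_n=(\E\|X_n\|^2/n)^{1/2}$. Restarting at $n$ gives, for $2n\le t$,
\begin{equation}\label{eq:var}
|u_{2n}-u_n|\le Cn^{\eta-1/2}.
\end{equation}
These errors are summable along powers of two, and $u_n$ is close to $1$ for bounded $n$. This proves (ii).

By (i) and (ii), the normalized block increments have third moment $O(n^\delta)$ for every $\delta>0$. Their number is of order $n^{1/4}$, and the oscillations inside the blocks are $o(\sqrt n)$. Donsker's theorem for triangular arrays gives (iii), with $v=\lim u_m^2$. \qed

\begin{lemma}\label{th:heat}
For $1\le n\le t$, $s\ge1$ and $z\in\ZZ^d$,
\begin{equation}\label{eq:heat}
\P(|X_n-z|\le s+n^\zeta)\le Cs^dn^{0.02-d/2}.
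\end{equation}
Moreover $G(z):=\sum_{n\le t}\P(X_n=z)\le C(1+|z|)^{2.2-d}$.
\end{lemma}
\prf Let $Q(n,s)=\sup_z\P(|X_n-z|\le s)$ and $\beta=1-1/(5d)$. We show by induction on $j\ge1$ that, for every $\delta>0$,
$$Q(n,s)\le C_{j,\delta}\,n^\delta(s/\sqrt n)^d\qquad\mbox{if }s\ge n^\zeta\vee n^{\beta^j/2}.$$
For $j=1$, use the block decomposition and Proposition \ref{th:BE}. The Berry--Esseen error is $O(n^{-1/10})$, and $n^{-1/10}\le(s/\sqrt n)^d$.

To pass from $j$ to $j+1$ we may assume $s\le n^{\beta/2}$. Let $m=\lfloor n^\beta\rfloor$ and restart at $n-m$. By Lemma \ref{th:clt} (i), up to a negligible term,
$$Q(n,s)\le Q(n-m,3n^{\beta/2+\delta})\,Q(m,2s).$$
The first factor is covered by the case $1$ and the second by the case $j$. As $\delta$ is arbitrary, this completes the induction.

Taking $\beta^j/2\le\zeta$ and $\delta=0.01$ gives (\ref{eq:heat}). To bound $G(z)$, use Lemma \ref{th:clt} (i) for $|z|\le n\le|z|^{2-\delta}$ and (\ref{eq:heat}) for larger $n$, with $\delta$ small. \qed

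\begin{lemma}\label{th:sparse}
\begin{description}
\item[(i)] Suppose that $|A\cap B(0,R)|\le C_*R^{2.5}$ for all $R\ge r\geq 1$, with $C_*\ge1$. Then, for $k\ge r^2$,
$$\P\big(\dist(X_n,A)\le n^\zeta\mbox{ for some }k\le n\le t\big)\le CC_*k^{-0.2}.$$
\item[(ii)] Let $r$ be large and $r^{8d\eta}\le s\le r^2$. The probability that $X$ spends more than $s^{2.2}$ instants of $[0,t]$ in a given ball of radius $2s$ is at most $r^{-4d}$.
\end{description}
\end{lemma}
\prf (i) By Lemma \ref{th:clt} (i), only the points of $A\cap B(0,2n^{0.51})$ matter at time $n$. By (\ref{eq:heat}) and $d\ge5$, they contribute at most $CC_*n^{1.275-2.48}$. Sum over $n\ge k$.

(ii) By (\ref{eq:heat}), a visit after time $r^{8d}$ has probability $O(r^{-6d})$. Let $n_*=r^{8d}\wedge t$, and let $\tau_j$ be the time of visit number $j\lceil s^{2.1}\rceil+1$. Restart at $\tau_j\wedge t$. Up to time $n_*$ the error is at most $s$, except with probability negligible in $r$. Outside this exceptional event, $\tau_{j+1}\le n_*$ forces the restart to spend at least $s^{2.1}$ instants in $B(0,5s)$. The expected number of such instants is at most
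$$1+\sum_{n\geq 1}\min(1,Cs^dn^{0.02-d/2})\le Cs^{2.02}.$$
Hence $\P(\tau_{j+1}\le n_*)\le\frac12\P(\tau_j\le n_*)$ up to a negligible term. Iterate $\lfloor s^{0.1}/2\rfloor$ times. \qed

\begin{lemma}\label{th:steer}
There is $C_1$, depending only on $d$, with the following property. If $\rho=2^m$ is large, $\rho^2\le t$ and $|y|=\rho$, then for some deterministic $k\le\rho^2$,
$$\P\big(|X_n-y|<\rho\mbox{ for }1\le n\le k,\ \ |X_k-y|\le\rho/10\big)\ge\rho^{-C_1}.$$
\end{lemma}
\prf By Lemma \ref{th:clt} (iii) there is $c=c(d)\in(0,1)$ such that, for large $n\le t$ and $|x|\le2\sqrt n$,
\begin{equation}\label{eq:tube}
\P\Big(\max_{i\le n}|X_i-ix/n|\le\sqrt n/100\Big)\ge2c .
\end{equation}
Let $y_j=2^{j-m}y$ and fix a large $j_0$. With probability bounded below, $X$ follows a given shortest path towards $y$ until it is within distance $d$ of $y_{j_0}$.

Stage $j$, for $j_0\le j<m$, starts within $2^j/10$ of $y_j$ and lasts $4^j$ steps. It succeeds if $X$ stays within $2^j/50$ of the uniform motion from its starting point to $y_{j+1}$. The distance to $y$ then remains below $\rho$. Let $p_j$ be the probability that everything succeeds before stage $j$. By (\ref{eq:tube}) and a restart, $p_{j+1}\ge2cp_j-\delta_j$, with $\delta_j$ negligible in $2^j$.

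Choose $j_1$ such that $\delta_j\le c^{j+1-j_0}p_{j_0}$ for $j\ge j_1$. For $j<j_1$ we have $p_{j+1}\ge cp_j$ by comparison with the simple random walk, which also satisfies (\ref{eq:tube}). By induction $p_m\ge c^{m-j_0}p_{j_0}$. Take $C_1=1+\log_2(1/c)$. \qed

\subsection{Defects}
We now study $X$ up to time $2t$. Fix
$$a=\lceil20(C_1+d)\rceil,\qquad\eta=\frac1{800ad},\qquad\kappa=\frac{2.2}{d-4.4}.$$
A {\em level} is an integer $m\ge m_0$, where $m_0$ is a large constant. Its scales are
$$\rho_m=2^m,\qquad\lambda_m=\rho_m^a,\qquad r_m=\lambda_m^{100},\qquad L_m=r_m^{4d}.$$
We drop the index when the level is clear. Note that $r^{8d\eta}=\rho$. A level is {\em active} if $r^{2.5}\le2t+1$, in which case $r^2\le t/2$.

Fix an active level and set $\psi(j)=\rho\vee j^{2\eta}$. Then $\psi(j)=\rho$ for $j\le2r^2$, and $\psi(j)\le j^\zeta$ for $j\ge r^2$. For all $j$,
\begin{equation}\label{eq:psi}
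\psi(j+r^2)\le2\psi(j),\qquad(r\vee j)^\eta\le\psi(j)/100 .
\end{equation}
For a site $y$, a set $A$ and a fresh walk $Z$, define the escape probability
$$e(y,A)=\P\big(\dist(y+Z_j,A)\ge\psi(j)/2\mbox{ for all }j\le t/2\big).$$
Let $\sigma_y$ be the hitting time of $B(y,\rho)$ by $X$. By Proposition \ref{th:harnack} (ii), there is $C_2$ such that $N_n(x)\le C_2K^*_x$ at the first visit to any site $x$. We say that $y$ is {\em tried} if
$$|y|\ge\rho,\qquad\sigma_y\le2t,\qquad N_{\sigma_y}(X_{\sigma_y})\le C_2\lambda .$$
Set $e_y=e(y,A_{\sigma_y})$ if $y$ is tried, and $e_y=0$ otherwise. This variable is $\cF_{\sigma_y}$-measurable. Let $\mu(z,s)=\sum_{y\in B(z,s)}e_y$.

A site $x$ has a {\em defect} at level $m$ if one of the following occurs:
\begin{description}
\item[(a)] $K_z>\lambda$ for some $z\in B(x,r^3)$;
\item[(b)] the level is active, and $\mu(z,s)>\lambda^{2.1}s^{2.2}$ for some $z\in B(x,r)$ and some power of two $s\in[\rho,r^2]$.
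\end{description}
The next lemma is deterministic. It says that the range is thin away from defects.

\begin{lemma}\label{th:thin}
Suppose that $x$ has no defect at any level $\ge m$. Then
\begin{description}
\item[(i)] $K^*\le\lambda_m$ on $B(x,3r_m^2)$;
\item[(ii)] $|A_{2t}\cap B(x,r_m)|\le r_m^{2.5}$;
\item[(iii)] if $m$ is active, $B(x,\lambda_m^\kappa)$ is not contained in $A_{2t}$.
\end{description}
\end{lemma}
\prf Let $x'\in B(x,3r_m^2)$. If $r_j^3<|z-x|\le r_{j+1}^3$ with $j\ge m$, then $K_z\le\lambda_{j+1}\le|z-x'|$. Since $K\le\lambda_m$ on $B(x,r_m^3)$, this proves (i).

Assertion (ii) is trivial at inactive levels, and we proceed by downward induction. Let $m$ be active. Regard $A=A_{2t}$ as a fixed set, let $x'\in A\cap B(x,r)$, and let $X'$ be a fresh walk translated so as to start at $x'$. By (ii) at higher levels, $|A\cap B(x',R)|\le CR^{2.5}$ for $R\ge r$. By Lemma \ref{th:sparse} (i), with probability at least $1/2$ we have $\dist(X'_n,A)>\psi(n)$ for all $r^2\le n\le t$.

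On this event let $k$ be the last time in $[0,t]$ at which $\dist(X'_k,A)\le\rho$. Then $k<r^2$, $\dist(X'_k,A)=\rho$, and $\dist(X'_n,A)\ge\psi(n)$ for $k\le n\le t$. For each possible value of $k$, restart $X'$ at the deterministic time $k$ and use (\ref{eq:restart}) and (\ref{eq:psi}). Summing over $k$ gives
$$\frac14\le\sum_yG(y-x')\,e(y,A),$$
where $y$ ranges over the points of $B(x',r^2)$ at distance exactly $\rho$ from $A$. By (i) each such $y$ is tried, and $e(y,A)\le e_y$ because $A_{\sigma_y}\subset A$.

Split the sum into dyadic shells. By Lemma \ref{th:heat} and the absence of defects, the points with $|y-x'|>\lambda^\kappa$ contribute at most
$$C\sum_{s=2^i>\lambda^\kappa}s^{2.2-d}\lambda^{2.1}s^{2.2}\le C\lambda^{-0.1}\le\frac18 .$$
Thus $B(x',\lambda^\kappa)$ contains a point outside $A$. Taking $x'=x$ when $x\in A$ proves (iii). We also get $\mu(x',\lambda^\kappa)\ge c$. Summing over $x'$ and using $d\kappa\le19$,
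$$|A\cap B(x,r)|\le C\lambda^{d\kappa}\mu(x,2r)\le C\lambda^{21.1}r^{2.2}\le r^{2.5}.\qquad\mbox{\qed}$$

\subsection{Defects do not percolate}
We use binary trees of scales, a standard device in dependent percolation (see e.g.\ R\'ath (2015)). An {\em $m$-tree rooted at $x$} is a set of pairs (site, level) of one of two forms:
\begin{itemize}
\item a singleton $\{(z,m)\}$ with $|z-x|\le L_m$;
\item if $m>m_0$, the union of two $(m-1)$-trees, rooted at $x$ and at a site $x'$ with $|x'-x|=L_m/2$.
\end{itemize}
All its sites lie in $B(x,L_m)$. Seen from one of its elements $(z,l)$, the others fall into groups indexed by $l<j\le m$. Group $j$ has at most $2^j$ elements, whose levels are less than $j$ and whose sites are at distance at least $L_j/3$ from $z$. The tree is {\em realized} if, for each of its elements $(z,l)$, the site $z$ has a defect at level $l$.

\begin{lemma}\label{th:joint}
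A tree ${\cal T}$ is realized with probability at most $\prod_{(z,l)\in{\cal T}}e^{-c\lambda_l}$.
\end{lemma}
\prf A defect at level $l$ has at most $L_l$ possible causes, namely a site in case (a) and a ball in case (b). Fix a cause for each element of ${\cal T}$. The causes of type (a) are handled by (\ref{eq:K}). Denote the causes of type (b) by $B(z_i,s_i)$ and their levels by $l_i$. We shall show that they all occur with probability at most $2\exp(-c\sum_i\lambda_{l_i})$. Taking the geometric mean of the two bounds and summing over the causes then proves the lemma, for $m_0$ large.

Let $y\in B(z_i,s_i)$ be tried at level $l_i$, and use the scales of that level. Call $y$ {\em successful} if, during $[\sigma_y,\sigma_y+t/2]$, the walk spends at most $s_i^{2.2}$ instants in $B(z_i,2s_i)$ and visits no $B(z_j,2s_j)$ with $j\ne i$. We claim that
\begin{equation}\label{eq:trial}
\P(y\mbox{ is successful}\,|\,\cF_{\sigma_y})\ge\frac{\rho^{-C_1}e_y-3r^{-4d}}{C_2\lambda}.
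\end{equation}

Let $x'=X_{\sigma_y}$ and $A=A_{\sigma_y}$. Then $|x'-y|=\rho$, $A\cap B(y,\rho)=\{x'\}$, and $x'$ has been visited once. Consider a fresh walk $X'$ from $x'$. Require that it approach $y$ as in Lemma \ref{th:steer}, up to time $k$, and that its restart at $k$ satisfy the event defining $e(y,A)$. By independence this has probability at least $\rho^{-C_1}e_y$. Now remove three events, each of probability at most $r^{-4d}$:
\begin{itemize}
\item the failure of (\ref{eq:restart}) with $L=r$;
\item more than $s_i^{2.2}$ instants in $B(z_i,2s_i)$ (Lemma \ref{th:sparse} (ii));
\item a visit to another ball, whose probability is at most $C\sum_{j>l_i}2^jr_j^{2d}L_j^{-2.8}$ by Lemma \ref{th:heat}.
\end{itemize}
On the remaining event, by (\ref{eq:psi}), for $j\le t/2$,
$$\dist(X'_{k+j},A)\ge\psi(j)/2-\rho/10-\psi(j)/50\ge2 .$$
For $1\le n\le k$, the neighbors of $X'_n$ lie in $B(y,\rho)$. So at no time $1\le n\le t/2$ does $X'_n$ have a neighbor in $A\setminus\{x'\}$. Along such a path, the true walk after $\sigma_y$ and the fresh walk have the same transition probabilities, except at the first step. For that step the true probability is at least $1/(C_2\lambda)$. This proves (\ref{eq:trial}).

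Next, successes are few. Cover $[0,2t]$ by four intervals of length $t/2$. In one of them take the earliest successful site, and say that it belongs to ball $i$. Each later time $\sigma_y$ in this interval is an instant spent in the doubled ball containing $y$. That ball must be ball $i$, and there are at most $s_i^{2.2}$ such instants. Each instant serves at most $(3\rho_{l_i})^d$ sites $y$. Therefore
$$\sum_i\frac{\#\{\mbox{successful }y\in B(z_i,s_i)\}}{\rho_{l_i}^d\,s_i^{2.2}}\le4\cdot3^d .$$
Let $\Lambda_i$ be the $i$th term of this sum, with the indicator of each success replaced by its conditional probability given $\cF_{\sigma_y}$. Group the sites according to the value of $\sigma_y$ and apply Proposition \ref{th:kh}. We get $\E\exp(c\sum_i\Lambda_i)\le2$.

Finally, if $\mu(z_i,s_i)>\lambda^{2.1}s_i^{2.2}$, then (\ref{eq:trial}) and $\rho^{C_1+d}\le\lambda^{0.05}$ give $\Lambda_i\ge\lambda$. Markov's inequality yields the announced bound. \qed

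\begin{lemma}\label{th:perco}
The probability that some nearest neighbor path joins $x$ to distance $L_m$ from $x$, using only sites that have a defect at some level $\le m$, is at most $\exp(-2^m)$.
\end{lemma}
\prf Such a path produces a realized $m$-tree rooted at $x$. Indeed, stop it when it reaches distance $L_m$. If one of its sites has a defect at level $m$, take the corresponding singleton. Otherwise $m>m_0$, and we argue by induction from $x$ and from the first site of the path at distance $L_m/2$.

Let $p_m$ be the sum of the bounds of Lemma \ref{th:joint} over the $m$-trees with a given root, and set $p_{m_0-1}=0$. Then
$$p_m\le(3L_m)^d\,(e^{-c\lambda_m}+p_{m-1}^2).$$
For $m_0$ large, $L_{m-1}^4\ge6L_m^3$. As $\lambda_m\ge4^m$, induction gives $p_m\le L_m^{-2d}\exp(-2^m)$. \qed

\subsection{Relaxed times}
The constant $m_0$ is now fixed. Choose $k_0\ge r_{m_0}^2$ so that the bound of Lemma \ref{th:sparse} (i), with $k=k_0$ and $C_*=2^{250a}$, is at most $1/8$.

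Suppose that $x$ has no defect at any level. By Lemma \ref{th:thin}, the ball $B(x,k_0)$ contains a site outside $A_{2t}$, and $K^*\le16^{k_0}\lambda_{m_0}$ on this ball. By Proposition \ref{th:harnack} (i), $\ell_{2t}$ is bounded there by a constant $M$.

We call a time $n$ {\em relaxed} if
$$\ell_n\le M\mbox{ on }B(X_n,k_0),\qquad|A_n\cap B(X_n,r_m)|\le r_m^{2.5}\mbox{ for all }m\ge m_0 .$$
This event belongs to $\cF_n$. A time $n\le2t$ is relaxed whenever $X_n$ has no defect.

We generate each step of a walk from a uniform variable, cutting $[0,1]$ into $2d$ intervals taken in a fixed order of the directions.

\begin{lemma}\label{th:relaxed}
Let $\sigma$ be a relaxed stopping time. With conditional probability at least $3/4$, the next $t$ steps of $X$ are those of the fresh walk driven by the same uniform variables, and $X$ avoids $A_\sigma$ during $[\sigma+k_0,\sigma+t]$.
\end{lemma}
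\prf The first $k_0$ steps only involve local times at most $M+k_0+1$. For small $\eps$ they agree with probability at least $7/8$. By Lemma \ref{th:sparse} (i), with probability at least $7/8$ the fresh walk started from $X_\sigma$ has no neighbor in $A_\sigma$, and is not in $A_\sigma$, from time $k_0$ to time $t$. On both events the two walks keep the same transition probabilities. \qed

\begin{lemma}\label{th:gap}
There is a constant $n_1$ such that, for $n_1\le n\le2t$, the probability that $[0,n]$ contains at least $n^{\eta/2}$ consecutive non relaxed times is at most $\pi(n)/3$.
\end{lemma}
\prf Let $\delta>0$ be small. Choose $m$ with $L_m\le n^\delta<L_{m+1}$, and set $D=L_m$. By Lemmas \ref{th:joint} and \ref{th:perco}, outside an event of probability $\exp(-n^c)$, no site of $B(0,n)$ has a defect at a level $>m$ or starts a path as in Lemma \ref{th:perco}. We discard this event. Then every piece of the trajectory on $[0,n]$ that gets to distance $D$ from its starting point contains a relaxed time.

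A run of non relaxed times thus has length at most $(3D)^d\max_x\ell_n(x)$. It suffices to show that, except with probability $o(\pi(n))$,
\begin{equation}\label{eq:lt}
\max_x\ell_n(x)\le D^{C},
\end{equation}
with an exponent $C$ that does not depend on $\delta$. This is the only place where hypothesis \ref{hyp:2} is used beyond $d\ge5$.

\smallskip
{\em Case (i).} Since $d\ge7$, we have $\kappa<0.85$. Let $m'$ be the first level with $\lambda_{m'}\ge(\log n)^{1.15}$. It is active for large $n$. By Lemma \ref{th:joint}, except with probability $o(\pi(n))$, no site of $B(0,n)$ has a defect at a level $\ge m'$. By Lemma \ref{th:thin}, each visited site $x$ is then within distance $\lambda_{m'}^\kappa$ of an unvisited one, and $K^*\le\lambda_{m'}$ in between. Proposition \ref{th:harnack} (i) gives
$$\log(1+W_n(x))\le\lambda_{m'}^\kappa\log(C\lambda_{m'})=o(\log n),$$
which implies (\ref{eq:lt}).

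\smallskip
{\em Case (ii).} Fix $x\in B(0,n)$. Define successive {\em sojourns}, each starting at a visit to $x$ and ending at the next exit from $B(x,2D)$. A sojourn completed before time $n$ contains a relaxed time at which the walk is at distance at least $D\ge k_0$ from $x$. Apply Lemma \ref{th:relaxed} at the first such time. With conditional probability at least $3/4$ the walk does not return to $x$ within $t$ steps. After two such occurrences no sojourn starts before time $2t$. So more than $D$ sojourns start by time $n$ with probability at most $e^{-cD}$.

By Proposition \ref{th:energy} and repeated use of Markov's inequality, $\Theta$ increases by more than $CD^{2d+2}$ during a given sojourn with probability at most $2^{-D}$. On the other hand $K^*_x\le\lambda_{m+1}\le D$. By Proposition \ref{th:harnack} (ii), each departure from $x$ before time $n$ adds at least $1/(CD\,w_n(x)^2)$ to $\Theta$. Hence, except with probability $e^{-cD}$,
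$$\frac{\ell_n(x)-1}{(1+\ell_n(x))^{2\alpha}}\le CD^{2d+4}.$$
Since $2\alpha<1$, a union bound over $x$ gives (\ref{eq:lt}). \qed

\subsection{End of the proof}
\noindent{\bf Proof of Proposition \ref{th:step}~: }
Let $\sigma\le2t$ be a stopping time. Run $X$ up to $\sigma$, and start a walk $Z$ with no past. From then on, each variable of a single i.i.d.\ uniform sequence is handed to $X$, to $Z$, or to both, as follows.

During a {\em joint phase} both walks use the same variables, and the phase ends when they take different steps. Then $X$ moves alone until it is at a relaxed time, $Z$ does the same, and a new joint phase begins. The first joint phase begins immediately. Once $X$ reaches time $2t$ or $Z$ reaches time $2t-\sigma$, the walks continue independently. Each variable is assigned before it is revealed. Hence $X$ has the right law, and $Z$ is a fresh walk independent of $\cF_\sigma$.

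Let $n_1\le n\le2t$, enlarging $n_1$ if necessary. On $\{\sigma\le n\}$, watch the construction until $X$ reaches time $n$ or $Z$ reaches time $n-\sigma$. Apply Lemma \ref{th:relaxed} to both walks. Each joint phase after the first lasts at least $t$ steps, or until we stop watching, with conditional probability at least $1/2$. Two such phases exhaust the available time. The number of phases therefore exceeds $n^{\eta/4}$ with probability at most $\exp(-cn^{\eta/4})\le\pi(n)/3$.

Now apply Lemma \ref{th:gap} to $X$ and to $Z$. With probability at least $1-\pi(n)$, the total number of steps not shared by the two walks is at most
$$S=2n^{\eta/4}(n^{\eta/2}+1).$$
When we stop watching, the two displacements differ by at most $S$, and the late walk has at most $S$ steps left to make. Thus $|X_n-X_\sigma-Z_{n-\sigma}|\le2S\le n^\eta$.

For $n<n_1$, take $\eps_0$ so small that the first joint phase ends in a disagreement by time $n_1$ with probability at most $\pi(n_1)$. This proves $(P_{2t})$. \qed

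\medskip
By induction $(P_t)$ holds for all powers of two $t$, so Lemmas \ref{th:clt} and \ref{th:heat} hold with no restriction on time. Lemma \ref{th:heat} gives $\sum_n\P(X_n=z)<\infty$ for every $z$. By (\ref{eq:var}), $u_m$ converges along powers of two. The number $v$ in Lemma \ref{th:clt} (iii) is therefore the same for all subsequences, and the walk is diffusive. This proves Theorem \ref{th:main}. \qed

\begin{thebibliography}{99}
\bibitem{B97} M. Bena\"{\i}m, (1997), \emph{Vertex-reinforced random walks and a conjecture of Pemantle}, Ann. Probab. {\bf 25}, 361--392.
\bibitem{BR} M. Bena\"{\i}m and O. Raimond, (2008), \emph{A class of non homogeneous self interacting random processes with applications to learning in games and vertex-reinforced random walks}, arXiv preprint.
\bibitem{BT} M. Bena\"{\i}m and P. Tarr\`es, (2011), \emph{Dynamics of vertex-reinforced random walks}, Ann. Probab. {\bf 39}, 2178--2223.
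\bibitem{Be} V. Bentkus, (2003), \emph{On the dependence of the Berry--Esseen bound on dimension}, J. Statist. Plann. Inference {\bf 113}, 385--402.
\bibitem{CK} J. Chen and G. Kozma, (2014), \emph{Vertex-reinforced random walk on $\ZZ$ with sub-square-root weights is recurrent}, C. R. Math. {\bf 352}, 521--524.
\bibitem{CT} A. Collevecchio and P. Tarr\`es, (2026), \emph{Transience and diffusion for once-reinforced random walk on periodic lattices}, arXiv:2612.32408.
\bibitem{CoT} C. Cotar and D. Thacker, (2017), \emph{Edge- and vertex-reinforced random walks with super-linear reinforcement on infinite graphs}, Ann. Probab. {\bf 45}, 2655--2706.
\bibitem{EK} D. Elboim and G. Kozma, (2026), \emph{Once-reinforced random walk in high dimensions}, arXiv:2601.17972.
\bibitem{ES} D. Elboim and A. Sly, (2022), \emph{Infinite cycles in the interchange process in five dimensions}, arXiv preprint.
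\bibitem{P} R. Pemantle, (1992), \emph{Vertex-reinforced random walk}, Probab. Theory Related Fields {\bf 92}, 117--136.
\bibitem{PV} R. Pemantle and S. Volkov, (1999), \emph{Vertex-reinforced random walk on $\ZZ$ has finite range}, Ann. Probab. {\bf 27}, 1368--1388.
\bibitem{Q} S. Qin, (2026), \emph{Recurrence of vertex-reinforced random walk on $\ZZ$}, arXiv:2612.44698.
\bibitem{R} B. R\'ath, (2015), \emph{A short proof of the phase transition for the vacant set of random interlacements}, Electron. Commun. Probab. {\bf 20}.
\bibitem{Sa} V. B. Sapozhnikov, (1994), \emph{Self-attracting walk with $\nu<1/2$}, J. Phys. A {\bf 27}, L151--L153.
\bibitem{Si} A. Singh, (2014), \emph{Recurrence for vertex-reinforced random walks on $\ZZ$ with weak reinforcements}, Electron. Commun. Probab. {\bf 19}.
\bibitem{T} P. Tarr\`es, (2004), \emph{Vertex-reinforced random walk on $\ZZ$ eventually gets stuck on five points}, Ann. Probab. {\bf 32}, 2650--2701.
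\bibitem{V1} S. Volkov, (2001), \emph{Vertex-reinforced random walk on arbitrary graphs}, Ann. Probab. {\bf 29}, 66--91.
\bibitem{V2} S. Volkov, (2006), \emph{Phase transition in vertex-reinforced random walks on $\ZZ$ with non-linear reinforcement}, J. Theoret. Probab. {\bf 19}, 691--700.
\end{thebibliography}
\end{document}
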